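# Separators for Set Systems with Minor-free Supports and Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local search gives approximation schemes for many unweighted covering and packing problems, provided that the underlying set system has planar or minor-free *supports*. The analysis fails with weights, and for many of these problems it has been open whether the weighted version is APX-hard. We show that supports suffice for a quasi-polynomial time approximation scheme (QPTAS) with arbitrary weights. Our main proof builds a clique minor from paths, as does the argument that Le and Wulff-Nilsen [LW24] used to bound VC dimension in minor-free digraphs. Specifically:

1. We prove a separator theorem for every set system with $K_h$-minor-free supports.
2. We derive deterministic QPTASes for weighted covering and weighted packing in all such systems.
3. We obtain the first QPTASes for weighted $r$-dominating set and $r$-scattered set in minor-free graphs with arbitrary edge lengths and no relaxation of $r$, and for facility location in minor-free digraphs.
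4. We obtain the first QPTASes for weighted hitting set and weighted dominating set of pseudo-disks, and more generally of non-piercing regions.

The algorithms see only the incidence matrix and the weights. They use neither an embedding nor the graph minor structure theorem.

## 1 Introduction

Mustafa and Ray [MR10] and Chan and Har-Peled [CH12] discovered that local search is a polynomial time approximation scheme (PTAS) for geometric hitting set and independent set. The analysis draws a planar graph on the union of two solutions and applies a separator theorem to it. It has since been extended to non-piercing regions [RR20] and to clustering in minor-free graphs [CKM19].

Much less is known when objects have weights. An improving exchange may have to replace one heavy object by very many light ones, so exchanges of bounded size no longer suffice. Two other methods are available. The first is LP rounding by quasi-uniform sampling [Var10, CGKS12], which is widely applicable but loses a constant factor. The second is the recursion of Adamaszek and Wiese [AW13], which guesses a closed curve of small complexity that splits the optimal solution cheaply. It gives QPTASes for weighted independent set of polygons [AHW19], for weighted set cover by pseudo-disks and by halfspaces in $\mathbb R^3$ [MRR15], and for weighted covering and packing in undirected planar graphs [PLW20].

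The second method relies on the curve, and it has not reached many of the problems that local search solves without weights. To our knowledge, only constant factors are known for weighted hitting set and weighted dominating set of pseudo-disks; see [ADEP21]. For weighted $r$-dominating set in minor-free graphs with edge lengths, the known schemes enlarge the radius to $(1+\epsilon)r$ [FL21, FL22]. This raises the following question.

> **Question.** Does the property behind the unweighted local search schemes also yield $(1+\epsilon)$-approximations for arbitrary weights, or can weights make these problems APX-hard?

We show that the property suffices, in quasi-polynomial time. Hence none of these problems is APX-hard unless $\mathrm{NP}\subseteq \mathrm{DTIME}(2^{\mathrm{polylog}\, n})$.

### 1.1 Supports and VC Dimension

A *set system* $(F,X)$ consists of a set $F$ of *objects*, a set $X$ of *clients*, and for each client $x$ a *range* $F(x)\subseteq F$ of objects that cover $x$. A set $O\subseteq F$ is a *cover* if it meets every range. It is a *packing* if it meets every range at most once.

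**Definition 1.** A *support* for $S\subseteq F$ is a graph with vertex set $S$ in which every nonempty set $F(x)\cap S$ induces a connected subgraph. The system is *$h$-supported* if every $S\subseteq F$ has a $K_h$-minor-free support.

Le and Wulff-Nilsen [LW24], extending Chepoi, Estellon, and Vaxès [CEV07], proved that balls in a $K_h$-minor-free digraph have VC dimension at most $h-1$. They join the points of a shattered set by shortest paths. If the paths of two disjoint pairs met, then exchanging their tails would put a point into a ball that excludes it. The paths therefore contain a clique minor. For their system of directed distance differences, they show that this weak form of disjointness is already enough to extract a minor.

Bounded VC dimension alone cannot answer our question: vertex cover has VC dimension at most 2 and is APX-hard. We work with the supports themselves.

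### 1.2 Our Results and Techniques

Let $n=|F|$, and let $L$ be the size of the input. Our two main results are the following.

**Theorem 1.** *Given an $h$-supported system with positive weights on the objects and $\epsilon\in(0,1)$, one can deterministically find a cover of weight at most $(1+\epsilon)$ times the minimum in time $n^{O(h^5\epsilon^{-4}\log^7 n)}L^{O(1)}$.*

**Theorem 2.** *Within the same time bound, one can find a packing of weight at least $(1-\epsilon)$ times the maximum.*

The support of an optimal solution has a small separator, but guessing this separator is not enough. To recurse, we must also know which *clients* belong to each side. In the plane, a curve encodes this information in a few words. An abstract support provides no such encoding.

We therefore separate all the objects, with respect to a probability distribution $\mu$ that estimates where the weight of the optimum lies. Call a client *shallow* if $\mu(F(x))\le\alpha$, and *deep* otherwise, for the threshold $\alpha$ below.

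**Theorem 3.** *Let $(F,X)$ be $h$-supported with $|F|\le n$, and let $\eta\in(0,1)$. Put*
$$\rho=1+\Big\lceil \frac4\eta\ln\frac{3n}{\eta}\Big\rceil,\qquad \kappa=\frac{3\rho}{\eta},\qquad \alpha=\frac1{200h^4\kappa\rho}.$$
*Given a distribution $\mu$ on $F$, one can partition $\{f:\mu(f)\le\alpha\}$ into sets $Z,A_1,A_2$, in time polynomial in the input size and $1/\eta$, so that:*

- *(a) $\mu(Z)\le\eta$ and $\mu(A_1),\mu(A_2)\le 2/3$;*
- *(b) the range of every shallow client lies in $A_1\cup Z$ or in $A_2\cup Z$.*

The proof is minor-building. In [LW24], shattering keeps the paths of disjoint pairs apart. Here shallowness plays that role: if no separator exists, we find random paths that rarely meet any fixed range of small measure. Random routing has been used in a similar way for minor-free graphs [BLR10], string graphs [Mat14], induced-minor-free graphs [KL24], and fat-minor-free graphs [BLPP26].

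Two difficulties remain. First, deep clients are not separated. By the VC dimension bound, a few objects cover all of them. Second, $\mu$ may be a poor estimate. In that case one of $Z,A_1,A_2$ holds much more of the optimum than $\mu$ predicts, so we guess which one and double its measure. This is iterative reweighting [BG95], with a three-way guess in place of a violated constraint. The resulting short list of splits drives a recursion in the style of [AW13].

Our first applications concern distances. A digraph is $K_h$-minor-free if its underlying undirected graph is.

**Corollary 1.** *For every fixed $h$, the following problems have QPTASes on $K_h$-minor-free inputs with arbitrary non-negative edge lengths.*

- *(i) Weighted $r$-dominating set in digraphs: find a minimum weight vertex set $S$ with $d(S\to v)\le r$ for every vertex $v$.*
- *(ii) Facility location in digraphs: find a vertex set $S$ minimizing $w(S)+\sum_v a_v\, d(S\to v)$, for given non-negative opening costs $w$ and demands $a_v$.*
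- *(iii) Weighted $r$-scattered set in undirected graphs: find a maximum weight vertex set with pairwise distances greater than $r$.*

Our other applications are geometric. A family of connected regions in the plane is *non-piercing* if $A\setminus B$ is connected for all members $A,B$. Pseudo-disks are an example. As in [RR20], regions are compact, bounded by disjoint Jordan curves, and in general position.

**Corollary 2.** *For non-piercing regions, weighted hitting set, weighted set cover, and weighted dominating set in the intersection graph have QPTASes. So does finding a maximum weight subfamily that covers each point of a given set at most once.*

We do not obtain a PTAS, and we do not improve the running time in the cases where a QPTAS was already known.

## 2 Preliminaries

We assume $h\ge3$ and $n\ge2$, and $\log$ denotes the binary logarithm. Deleting objects or clients preserves being $h$-supported. We keep the original value of $n$ in the parameters of all such subsystems.

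**Lemma 1.** *Given a distribution $\mu$ on the objects of an $h$-supported system, one can find in polynomial time at most $s=\lceil h\ln(n+1)/\alpha\rceil$ objects that cover all deep clients.*

*Proof.* If the ranges shattered a set $S$ of $h$ objects, then every pair in $S$ would be an edge of every support for $S$. Thus the VC dimension is at most $h-1$. By the Sauer–Shelah lemma, there are at most $(n+1)^{h-1}$ distinct ranges.

An object drawn from $\mu$ hits each deep range with probability greater than $\alpha$. So some object hits an $\alpha$ fraction of the distinct deep ranges not yet hit. After $s$ greedy choices, at most $(n+1)^{h-1}e^{-\alpha s}<1$ of them remain. ∎

For a nonempty set $O\subseteq F$ and a positive distribution $\mu$, define
$$\Phi_O(\mu)=\sum_{f\in O}\frac{w(f)}{w(O)}\log\mu(f).$$
We always have $\Phi_O\le0$, and $\Phi_O\ge-\log n$ for the uniform distribution. To *scale* a set $T$ by $c$ is to multiply $\mu$ by $c$ on $T$ and renormalize. This changes $\Phi_O$ by exactly
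$$\frac{w(O\cap T)}{w(O)}\log c-\log\big(1+(c-1)\mu(T)\big).\tag{1}$$

## 3 Separators for Supported Set Systems

In this section, we prove Theorem 3. Among the objects with $\mu(f)\le\alpha$, let $Z_0$ consist of those with $\mu(f)<\eta/(3n)$. Then $\mu(Z_0)\le\eta/3$.

Let $\Gamma$ be the graph on the objects with $\eta/(3n)\le\mu(f)\le\alpha$ in which two objects are adjacent if they cover a common shallow client. For each edge, fix one such client as its *witness*.

### 3.1 The Algorithm

We use standard region growing [LR99].

**Lemma 2.** *For any $B\subseteq V(\Gamma)$, one can partition $V(\Gamma)\setminus B$ in polynomial time into a set $Z'$ with $\mu(Z')\le\eta/3$ and pairwise non-adjacent clusters. Each cluster has a root that is joined to every vertex of the cluster by a path in the cluster with at most $\rho$ vertices.*

*Proof.* Pick a root in the remaining graph, initially $\Gamma-B$, and let $U_j$ be its ball of radius $j$ in that graph. Take the least $j$ with $\mu(U_{j+1})\le(1+\eta/3)\mu(U_j)$. Make $U_j$ a cluster, add $U_{j+1}\setminus U_j$ to $Z'$, delete $U_{j+1}$, and repeat.

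Each deleted layer has at most $\eta/3$ times the measure of its cluster, so $\mu(Z')\le\eta/3$. Moreover, $1\ge\mu(U_j)\ge(1+\eta/3)^j\eta/(3n)$ and $\ln(1+\eta/3)\ge\eta/4$. Hence $j+1\le\rho$. ∎

Give each vertex $f$ of $\Gamma$ a *load* $\ell(f)$, initially 0, and let $M=\lceil3n/\eta\rceil$. For $t=1,\dots,M$, do the following.

- **(Step 1).** Apply Lemma 2 with $B=\{f:\ell(f)\ge\kappa M\mu(f)\}$.
- **(Step 2).** If every cluster has measure at most $2/3$, put $Z=Z_0\cup B\cup Z'$. Add clusters to $A_1$ in decreasing order of measure until $\mu(A_1)\ge1/3$ or none remain. Put the other clusters in $A_2$ and stop.
- **(Step 3).** Otherwise, let $C_t$ be the cluster of measure greater than $2/3$, and let $z_t$ be its root. For each $v\in C_t$, let $\pi_t(v)$ be the path from $z_t$ to $v$ given by Lemma 2, and add $\mu(v)$ to the load of every vertex of $\pi_t(v)$.

Suppose that the algorithm stops in Step 2. Each round adds at most $\rho$ to the total load, so $\mu(B)\le\rho/\kappa=\eta/3$ and $\mu(Z)\le\eta$. The grouping gives $\mu(A_1),\mu(A_2)\le2/3$, which proves (a).

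Every object in a shallow range has measure at most $\alpha$. Those in $\Gamma$ form a clique, which meets at most one cluster. This proves (b).

### 3.2 Building a Clique Minor

It remains to show that the algorithm stops in Step 2. Suppose instead that it executes Step 3 in all $M$ rounds. A round increases $\ell(f)$ by at most 1, and only when $f\notin B$. Since $M\mu(f)\ge1$, the final loads satisfy
$$\ell(f)\le\kappa M\mu(f)+1\le2\kappa M\mu(f).\tag{2}$$

Let $J$ be obtained from $K_h$ by replacing each edge with a path of four edges. It has at most $2h^2$ edges. For each vertex $a$ of $J$, choose $t(a)\in\{1,\dots,M\}$ uniformly and independently. Then, independently for each edge $e=ab$ of $J$, draw $v_e$ from $\mu$ conditioned on $C_{t(a)}\cap C_{t(b)}$. This intersection has measure greater than $1/3$.

Let $W_e$ be the walk in $\Gamma$ from $z_{t(a)}$ to $z_{t(b)}$ formed by $\pi_{t(a)}(v_e)$ and $\pi_{t(b)}(v_e)$. Its *shadow* $\mathsf{Sh}(e)\subseteq F$ is the union of its vertex set and the ranges of the witnesses of its edges. The walk has at most $2\rho$ vertices and at most $2\rho$ edges, so
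$$\mu(\mathsf{Sh}(e))\le4\rho\alpha.\tag{3}$$

**Claim 1.** *With positive probability, $W_{e'}$ avoids $\mathsf{Sh}(e)$ for all edges $e,e'$ of $J$ with no common endpoint.*

*Proof.* Let $e'=ab$. Given $t(a)$ and $t(b)$, each $v\in C_{t(a)}$ is drawn as $v_{e'}$ with probability at most $3\mu(v)$. Averaging over $t(a)$, a vertex $f$ of $\Gamma$ lies on $\pi_{t(a)}(v_{e'})$ with probability at most $3\ell(f)/M$. The same bound holds for $b$. By (2), every object $f$ satisfies
$$\Pr[f\in W_{e'}]\le12\kappa\mu(f).$$

If $e$ and $e'$ have no common endpoint, then $W_e$ and $W_{e'}$ are independent. By (3), $W_{e'}$ meets $\mathsf{Sh}(e)$ with probability at most $48\kappa\rho\alpha$. There are at most $4h^4$ ordered pairs of edges, and $192h^4\kappa\rho\alpha<1$. ∎

Fix an outcome as in Claim 1. Let $S$ be the set of all objects on the walks, and let $\Sigma$ be a $K_h$-minor-free support for $S$. Put $T_e=\mathsf{Sh}(e)\cap S$.

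**Claim 2.** *Each $T_e$ is connected in $\Sigma$. If $T_e\cap T_{e'}\ne\emptyset$, then some edge of $J$ has a common endpoint with each of $e$ and $e'$.*

*Proof.* For an edge of $W_e$ with witness $x$, the set $F(x)\cap S$ is connected in $\Sigma$ and contains both ends of that edge. Consecutive such sets along $W_e$ intersect, and their union is $T_e$. If $W_e$ has no edge, then $T_e$ is a single vertex. This proves the first statement.

An object in $T_e\cap T_{e'}$ belongs to $S$, so it lies on some walk $W_{e''}$. This walk meets both shadows. By Claim 1, $e''$ has a common endpoint with $e$ and with $e'$. ∎

We now construct the minor. For each original vertex $a$ of $K_h$, let $H_a$ be the union of $T_e$ over the edges $e$ of $J$ at $a$. It is connected, since all these sets contain $z_{t(a)}$. For each pair of original vertices $a,b$, let $Q_{ab}$ be the union of $T_e$ over the two middle edges of the path replacing $ab$. It is connected and meets both $H_a$ and $H_b$.

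Original vertices are at distance four in $J$, so the sets $H_a$ are pairwise disjoint by Claim 2. An edge of $J$ that has a common endpoint with a middle edge of the $ab$ path lies on that path. It therefore has no common endpoint with a middle edge of another path, or with an edge at an original vertex $c\notin\{a,b\}$. By Claim 2, $Q_{ab}$ is disjoint from every other $Q_{a'b'}$ and from every such $H_c$.

In each $Q_{ab}$, choose a path from $H_a$ to $H_b$ whose interior avoids both sets. These interiors are disjoint from each other and from all the sets $H_c$. Thus $\Sigma$ has a $K_h$ minor. This contradiction proves Theorem 3. ∎

## 4 Approximation Schemes

We prove approximation ratios $1\pm O(\epsilon)$; rescaling $\epsilon$ gives the theorems. We may assume $1/n\le\epsilon\le1/20$, since exhaustive search meets the time bound when $\epsilon<1/n$.

Let $D=O(\log n)$ be the least integer with $(20/19)^D>n^2/\epsilon$. Put $\gamma=\epsilon/D$ and $\eta=\gamma/3$. Take $\alpha$ from Theorem 3 and $s$ from Lemma 1. Then
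$$1/\alpha=O(h^4\epsilon^{-3}\log^5n),\qquad s=O(h^5\epsilon^{-3}\log^6n).$$

Call an output $(Z,A_1,A_2)$ of Theorem 3 *good* for a nonempty set $O$ if
$$w(O\cap Z)\le\gamma\, w(O)\qquad\text{and}\qquad w(O\cap A_i)\le0.9\,w(O)\quad\text{for } i=1,2.$$

**Lemma 3.** *If $(Z,A_1,A_2)$ is not good for $O$, then scaling one of the three sets by 2 increases $\Phi_O$ by at least $\gamma/2$.*

*Proof.* We apply (1). If the condition on $Z$ fails, scaling $Z$ gains at least $\gamma-\log(1+\gamma/3)\ge\gamma/2$. If the condition on $A_i$ fails, scaling $A_i$ gains at least $0.9-\log(5/3)>0.16>\gamma/2$. ∎

### 4.1 Weighted Covering

**Lemma 4.** *For any subsystem $(F',Y)$ with $F'\neq\emptyset$, one can list $n^{O(1/\gamma)}$ triples $(N,Y_1,Y_2)$, in polynomial time per triple, such that:*

- *(a) in each triple, $Y_1,Y_2\subseteq Y$, and $N$ is a set of at most $s$ objects of $F'$ that covers $Y\setminus(Y_1\cup Y_2)$;*
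- *(b) for every nonempty cover $O\subseteq F'$ of $Y$, there are a triple and covers $O_1,O_2$ of $Y_1,Y_2$ with*
$$w(O_1)+w(O_2)\le(1+\gamma)w(O),\qquad w(O_1),w(O_2)\le\tfrac{19}{20}w(O).$$

*Proof.* Build a ternary tree of distributions on $F'$, of depth $\lfloor2\log n/\gamma\rfloor$, with the uniform distribution at the root. At each node, apply Theorem 3. The three children are obtained by scaling $Z$, $A_1$, or $A_2$ by 2.

Each node contributes one triple. The set $N$ covers the deep clients and comes from Lemma 1. The set $Y_1$ consists of the shallow clients whose range lies in $A_1\cup Z$, and $Y_2$ consists of the other shallow clients. This gives (a).

Now fix $O$. Starting at the root, follow the child given by Lemma 3 as long as the current partition is not good for $O$. The potential starts at $-\log n$ or higher, gains at least $\gamma/2$ per step, and cannot exceed 0. So we reach a good partition within the tree.

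At that node, put $O_i=O\cap(A_i\cup Z)$. By Theorem 3(b), $O_i$ covers $Y_i$. Finally, $w(O_1)+w(O_2)\le w(O)+w(O\cap Z)$ and $w(O_i)\le(0.9+\gamma)w(O)$. This gives (b). ∎

We now prove Theorem 1.

**Preprocessing.** Guess the largest weight $w^*$ in an optimal cover and delete all heavier objects. Discard the guess if no cover remains. Buy all objects of weight less than $\epsilon w^*/n$, and delete them together with the clients they cover. For the correct guess, this costs at most $\epsilon$ times the optimum.

After scaling, all remaining weights lie in $[1,n/\epsilon]$. Write $(F,X)$ for the remaining system, and $\mathsf{opt}(Y)$ for the minimum weight of a cover of $Y\subseteq X$.

**The algorithm.** Let $b=\lceil s/\epsilon\rceil$. The procedure $\mathsf{Cover}(Y,j)$ returns $\emptyset$ if $Y=\emptyset$. Otherwise, it returns the lightest of the following candidates, each of which covers $Y$.

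- The set $F$, and every cover of $Y$ with at most $b$ objects.
- If $j\ge1$, consider every set $H$ of exactly $b$ objects. Let $F_H$ be the objects no heavier than the lightest member of $H$, and let $Y_H$ be the clients of $Y$ not covered by $H$. For every triple listed by Lemma 4 for $(F_H,Y_H)$, form the candidate
$$H\cup N\cup\mathsf{Cover}(Y_1,j-1)\cup\mathsf{Cover}(Y_2,j-1).$$

**Lemma 5.** *If $\mathsf{opt}(Y)<(20/19)^j$, then $\mathsf{Cover}(Y,j)$ has weight at most $(1+\epsilon)(1+\gamma)^j\,\mathsf{opt}(Y)$.*

*Proof.* We use induction on $j$. If $j=0$, then $\mathsf{opt}(Y)<1$, so $Y=\emptyset$.

Let $j\ge1$, and let $O^*$ be an optimal cover of $Y$. If $|O^*|\le b$, then $O^*$ is a candidate. Otherwise, let $H$ consist of its $b$ heaviest objects. Then $O=O^*\setminus H$ is a nonempty subset of $F_H$ that covers $Y_H$.

Take the triple that Lemma 4(b) provides for $O$. Every object of $F_H$ weighs at most $w(H)/b$, so $w(N)\le\epsilon\, w(H)$. Also, $\mathsf{opt}(Y_i)\le w(O_i)<(20/19)^{j-1}$. By induction, the candidate has weight at most
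$$(1+\epsilon)w(H)+(1+\epsilon)(1+\gamma)^{j-1}\big(w(O_1)+w(O_2)\big)\le(1+\epsilon)(1+\gamma)^jw(O^*).\qquad∎$$

Since $\mathsf{opt}(X)\le n^2/\epsilon$, the call $\mathsf{Cover}(X,D)$ has ratio at most $(1+\epsilon)e^\epsilon=1+O(\epsilon)$.

**Running time.** Each call makes $n^{O(b+1/\gamma)}=n^{O(b)}$ recursive calls, and the recursion has depth $D$. Since $bD=O(h^5\epsilon^{-4}\log^7n)$, Theorem 1 follows. ∎

### 4.2 Weighted Packing

A range contains at most one object of a packing. A deep client is therefore evidence that $\mu$ is a poor estimate, and we respond by lowering the measure of its range.

**Lemma 6.** *For any nonempty $F'\subseteq F$, one can list, in time $n^{O(1/\alpha)}L^{O(1)}$, at most $n^{O(1/\alpha)}$ pairs $(A_1,A_2)$ of disjoint subsets of $F'$ such that:*

- *(a) no range meets both sets of a pair;*
- *(b) if $O\subseteq F'$ is a nonempty packing whose objects each weigh at most $\frac\alpha4w(O)$, then some pair satisfies*
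$$w(O\cap A_1)+w(O\cap A_2)\ge(1-\gamma)w(O),\qquad w(O\cap A_1),\,w(O\cap A_2)\le0.9\,w(O).$$

*Proof.* Build a tree of distributions on $F'$, of depth $\lfloor4\log n/\alpha\rfloor$, with the uniform distribution at the root. There are two kinds of nodes.

Suppose that some range or singleton $T$ has $\mu(T)>\alpha$. Then the node has one child, obtained by scaling $T$ by $1/2$. For $O$ as in (b), we have $|O\cap T|\le1$. By (1), $\Phi_O$ increases by at least $-\alpha/4-\log(1-\alpha/2)\ge\alpha/4$.

Otherwise, all clients are shallow, and Theorem 3 partitions all of $F'$. We list $(A_1,A_2)$, which satisfies (a), and create three children as in Lemma 4. If the partition is not good for $O$, then one child increases $\Phi_O$ by at least $\gamma/2\ge\alpha/4$.

The potential can increase by at most $\log n$ in total. Hence some node of the second kind has a good partition, and its pair satisfies (b). ∎

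We now prove Theorem 2.

**Preprocessing.** Let $w^*$ be the largest weight. It is at most the optimum, since a single object is a packing. Delete all objects of weight less than $\epsilon w^*/n$, and scale the other weights into $[1,n/\epsilon]$. This loses at most an $\epsilon$ fraction of the optimum.

**The algorithm.** Let $b'=\lceil4/(\alpha\gamma)\rceil$. The procedure $\mathsf{Pack}(A,j)$ returns the heaviest of the following candidates.

- Every packing in $A$ with at most $b'$ objects.
- If $j\ge1$, consider every packing $H\subseteq A$ of exactly $b'$ objects. Let $A_H$ be the objects of $A\setminus H$ that share no client with $H$. If $A_H\ne\emptyset$, then for every pair listed by Lemma 6 for $A_H$, form the candidate
$$H\cup\mathsf{Pack}(A_1,j-1)\cup\mathsf{Pack}(A_2,j-1).$$

By Lemma 6(a), all candidates are packings.

**Lemma 7.** *If an optimal packing $O^*\subseteq A$ has weight less than $(20/19)^j$, then $\mathsf{Pack}(A,j)$ has weight at least $(1-\gamma)^jw(O^*)$.*

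*Proof.* We use induction on $j$. The claim holds if $|O^*|\le b'$, which includes the case $j=0$. Otherwise, let $H$ consist of the $b'$ heaviest objects of $O^*$, and put $O=O^*\setminus H\subseteq A_H$.

If $w(O)\le\gamma\, w(H)$, then the candidate $H$ suffices. If not, each object of $O$ weighs at most
$$\frac{w(H)}{b'}<\frac{w(O)}{\gamma b'}\le\frac\alpha4w(O).$$
Take the pair given by Lemma 6(b). We have $w(O\cap A_i)<(20/19)^{j-1}$, but $A_i$ might contain a heavier packing, so we check the induction hypothesis.

Let $O_1^*$ be an optimal packing in $A_1$. Then $H\cup O_1^*\cup(O\cap A_2)$ is a packing in $A$. By the optimality of $O^*$,
$$w(O_1^*)\le w(O)-w(O\cap A_2)\le w(O\cap A_1)+\gamma\, w(O)\le\tfrac{19}{20}w(O).$$
The same holds for $A_2$, so induction applies to both sets. The candidate has weight at least
$$w(H)+(1-\gamma)^{j-1}\big(w(O\cap A_1)+w(O\cap A_2)\big)\ge(1-\gamma)^jw(O^*).\qquad∎$$

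The call $\mathsf{Pack}(F,D)$ has ratio at least $(1-\gamma)^D\ge1-\epsilon$. It takes time $n^{O(b'D)}L^{O(1)}$, and $b'D=O(h^4\epsilon^{-4}\log^7n)$. Theorem 2 follows. ∎

## 5 Applications

### 5.1 Balls in Minor-free Digraphs

Let $G$ be a $K_h$-minor-free digraph with non-negative edge lengths. Give each object $f$ a vertex $p_f$ and a radius $r_f$. Give each client $x$ a vertex $q_x$ and a radius $r_x$. Define
$$F(x)=\{f: d(p_f\to q_x)\le r_f+r_x\}.$$

The next lemma applies the exchange of tails in [LW24] to Voronoi cells. Contracting Voronoi cells is a known way to obtain such graphs in the undirected case [CKM19, BC26].

**Lemma 8.** *This system is $h$-supported.*

*Proof.* Fix $S\subseteq F$ and a total order on $S$. For every vertex $y$ reachable from some $p_f$ with $f\in S$, let its *owner* be the object $f\in S$ minimizing $d(p_f\to y)-r_f$. Break ties by the order. The *cell* of $f$ is the set of vertices it owns.

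Suppose that $y$ lies on a shortest path from $p_f$ to a vertex $z$, where $f\in S$, and let $g$ be the owner of $y$. Then
$$d(p_g\to z)-r_g\le d(p_g\to y)-r_g+d(y\to z)\le d(p_f\to z)-r_f.\tag{4}$$
If $g\ne f$, then either the second inequality is strict or $g$ precedes $f$. In both cases, $f$ does not own $z$. Consequently, if $f$ owns $z$, then it owns the whole path. So every nonempty cell is connected and contains its vertex $p_f$.

Ignore directions, delete the vertices without an owner, and contract each cell. Add each object $f$ with an empty cell as a leaf attached to the owner of $p_f$. The resulting graph on $S$ is a minor of $G$ with added leaves, so it is $K_h$-minor-free.

Now let $f\in F(x)\cap S$. By (4) with $z=q_x$, all owners along a shortest path from $p_f$ to $q_x$ belong to $F(x)$. The first of them is $f$ or is adjacent to $f$. Thus $f$ is connected to the owner of $q_x$ within $F(x)\cap S$, and the graph is a support. ∎

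*Proof of Corollary 1.* Objects of weight zero can be bought in a covering problem and discarded in a packing problem, so we may assume positive weights.

For (i), make every vertex an object of radius $r$ and a client of radius 0. Apply Lemma 8 and Theorem 1.

For (ii), make every facility an object of radius 0. For a vertex $v$ with $a_v>0$, let $d_1<\dots<d_t$ be its distinct finite distances from the facilities. Create $t$ clients at $v$, with radii $d_1,\dots,d_t$. For each $i<t$, add a private object of weight $a_v(d_{i+1}-d_i)$ that covers only the $i$-th client.

Private objects can be added to any support as leaves or isolated vertices, so the system remains $h$-supported. If the nearest open facility is at distance $d_k$ from $v$, then the private objects needed at $v$ have total weight $a_v(d_k-d_1)$. The facility location objective therefore equals the covering objective plus a non-negative constant. Theorem 1 applies.

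For (iii), choose a shortest path for each pair of vertices at distance at most $r$, and subdivide an edge if necessary so that its midpoint is a vertex. This preserves distances and $K_h$-minor-freeness. Make the original vertices objects of radius $r/2$, and all vertices clients of radius 0. Two objects share a client exactly when their distance is at most $r$. Apply Lemma 8 and Theorem 2. ∎

### 5.2 Non-piercing Regions

We use the following result.

**Theorem 4 (Raman and Ray [RR20]).** *Let $\mathcal R$ and $\mathcal B$ be finite families of regions in the plane, each of which is non-piercing. There is a planar graph on $\mathcal B$ in which, for every $R\in\mathcal R$, the members of $\mathcal B$ that intersect $R$ induce a connected subgraph.*

Either family may be a set of points, viewed as tiny disjoint disks.

*Proof of Corollary 2.* A subfamily of a non-piercing family is non-piercing. Hence the system with objects $\mathcal B$, clients $\mathcal R$, and coverage by intersection is 5-supported.

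Take $\mathcal B$ to be the points for hitting set, $\mathcal R$ to be the points for set cover, and $\mathcal R=\mathcal B$ for dominating set. In each case, apply Theorem 1. For the packing problem, take $\mathcal R$ to be the points and apply Theorem 2. ∎

## 6 Conclusion

We have shown that minor-free supports suffice for quasi-polynomial approximation schemes with arbitrary weights. Three questions remain. First, is there a PTAS? To our knowledge, this is open even for weighted set cover by disks. Our recursion guesses heavy objects at each of logarithmically many levels, so a better separator alone would not give one. Second, do the schemes extend to arbitrary demands or capacities on the clients? A deep client with a large demand cannot be satisfied by the few objects of Lemma 1. Third, does Theorem 3 hold with a threshold $\alpha$ that depends only on $h$ and $\eta$?
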